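\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\SL{{\rm SL}}
\def\eps{\varepsilon}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\cQ{{\mathcal Q}}
\def\cD{{\mathcal D}}
\def\cP{{\mathcal P}}
\def\fS{{\mathfrak S}}

\title{How fast does the probability that a random integral quadratic form has an integral zero converge?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n$ and every smooth distribution, including the Gaussian Orthogonal Ensemble, we determine up to $O(X^{-1+\eps})$ the probability that an integral quadratic form in $n$ variables with coefficients of size $X$ is isotropic. The main case is $n=3$, where the probability tends to $0$ and only its leading asymptotic was known. There we give an explicit main term, governed by $\zeta(s)^{1/2}$, and we prove that the exponent $-1$ is best possible. As a consequence we obtain a complete asymptotic expansion in Serre's problem on conics with a rational point.
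\end{abstract}

\section{Introduction}

Call an integral form $Q=\sum_{1\le i\le j\le n}c_{ij}x_ix_j$ \emph{isotropic} if it vanishes at a nonzero point of $\Z^n$. For a function $D$ on the space of real forms, put
\[
\rho_n^D(X)=X^{-n(n+1)/2}\sum_{Q\text{ integral, isotropic}}D(Q/X).
\]
We consider two kinds of probability density $D$. A \emph{smooth distribution} is a Schwartz function, such as the density of the Gaussian Orthogonal Ensemble (GOE). A \emph{uniform distribution} is constant on a compact convex set and zero elsewhere. The same sum over all integral forms is $1+O(X^{-1})$, and is $1+O(X^{-A})$ for every $A$ in the smooth case. So $\rho_n^D(X)$ is, to this accuracy, the probability of isotropy at scale $X$.

Bhargava, Cremona, Fisher, Jones and Keating \cite{BCFJK}, building on \cite{PV}, showed that $\rho_n^D(X)$ tends to $\rho_n^D=\rho_n^D(\infty)\prod_p\rho_n(p)$, the product of the local probabilities of isotropy, and they evaluated the factors. We ask how large $\rho_n^D(X)$ is for finite $X$.

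The question is hardest for $n=3$, where $\rho_3^D=0$. For boxes, Serre \cite{Se} proved $\rho_3^D(X)\ll(\log X)^{-1/2}$, and Hooley \cite{Ho} proved the matching lower bound. Recently Gamburd, Ghosh, Sarnak and Whang \cite{GGSW} obtained an asymptotic formula of this order in convex regions. (They count primitive forms with even cross terms.) Their proof uses the equidistribution theorem of Eskin and Oh \cite{EO} and gives no error term. For the conjectural framework see \cite{LRS}, and for families with many parameters see \cite{So}.

To describe our main term, let $N(Q)$ be $-4$ times the determinant of the symmetric matrix of a ternary form $Q$. It is an integer when $Q$ is integral. Define $\fS(N)$ by
\begin{equation}\label{Z}
Z(s)=\sum_{N\ge1}\frac{\fS(N)}{N^s}=\frac2{\zeta(3)}\prod_p\frac12\left(\frac1{(1-p^{-s})(1-p^{-1-2s})}+\frac1{(1-p^{-1-s})(1-p^{-2s})}\right).
\end{equation}
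Let $\sigma_D(t)$ be the integral of $D\,|dQ/dN|$ over the indefinite forms with $N(Q)=t$, where $dQ=\prod dc_{ij}$, and set
\[
I_D(X)=X^{-3}\sum_{N\ne0}\fS(|N|)\,\sigma_D(N/X^3).
\]

\begin{theorem}\label{ternary}
If $D$ is a Schwartz function, then for every $\eps>0$
\[
\rho_3^D(X)=I_D(X)+O(X^{-1+\eps}).
\]
If $D$ is a uniform distribution, the same holds with error $O(X^{-2/7+\eps})$.
\end{theorem}

One might expect a smooth weight to allow a much smaller error. It does not.

\begin{theorem}\label{optimal}
The Schwartz functions $D$ such that $\rho_3^D(X)=I_D(X)+O(X^{-1-\delta})$ for some $\delta>0$ form a meagre subset of Schwartz space. In particular, there is a smooth distribution for which the exponent $-1$ in Theorem~\ref{ternary} cannot be lowered.
\end{theorem}

The other values of $n$ are easier.

\begin{theorem}\label{other}
Let $n\ne3$ and let $D$ be a smooth or uniform distribution. Then $\rho_n^D(X)=\rho_n^D+O(X^{-1+\eps})$. For the uniform distribution on $[-\frac12,\frac12]^{n(n+1)/2}$ and $n\ge4$, the error is not $o(X^{-1})$.
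\end{theorem}

The function $Z_0(s)=Z(s)\zeta(s)^{-1/2}$ is given by an Euler product that converges absolutely for $\Re s>1/2$. Put
\[
M_D(s)=\int_{Q\text{ indefinite}}D(Q)|N(Q)|^{s-1}dQ,\qquad
R_D(X)=\frac1\pi\int_{3/5}^1|\zeta(s)|^{1/2}Z_0(s)M_D(s)X^{3s-3}ds .
\]
Evaluating $I_D(X)$, we arrive at the following quantitative form of the main theorem of \cite{BCFJK}.

\begin{theorem}\label{main}
Let $D$ be a smooth or uniform distribution. For some $c>0$,
\[
\rho_n^D(X)=\begin{cases}
O(X^{-1+\eps})&\text{if }n\le2;\\
R_D(X)+O(e^{-c\sqrt{\log X}})&\text{if }n=3;\\
\rho_n^D(\infty)\prod_p\rho_n(p)+O(X^{-1+\eps})&\text{if }n\ge4.
\end{cases}
\]
If $D$ is smooth and $\zeta(s)\ne0$ for $\Re s>\theta$, where $\theta\ge2/3$, then the error for $n=3$ is $O(X^{3\theta-3+\eps})$.
\end{theorem}

Expanding the integrand of $R_D$ at $s=1$ gives a complete asymptotic series
\[
\rho_3^D(X)\sim\sum_{j\ge0}\frac{c_j}{(\log X)^{j+1/2}},\qquad
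c_0=\frac{2\rho_3^D(\infty)}{\sqrt{3\pi}}\prod_p\Bigl(1-\frac{p}{2(p+1)^2}\Bigr)\Bigl(1-\frac1p\Bigr)^{-1/2}.
\]
The first term corresponds to the local density in \cite[Remark 1.4]{GGSW}, since $\log|N|$ is usually about $3\log X$. The zero-free half-plane $\Re s>7/8$ of the preprint \cite{OAI} gives the error $O(X^{-3/8+\eps})$ in Theorem~\ref{main}. The Riemann hypothesis, a proof of which was announced in \cite{Al}, gives $O(X^{-1+\eps})$. Nothing below depends on either work.

This paper is organized as follows. In Section~\ref{s2} we show that the count of isotropic ternary forms changes by only $O(X^{5+\eps})$ when the weight is moved by a rational unipotent subgroup. Poisson summation produces sums of Sali\'e type, like those in Jacquet's study of orthogonal periods \cite{Ja}, and we bound them by the large sieve. In Section~\ref{s3} we deduce that the count is close to its mean over all unimodular lattices, and so prove Theorems~\ref{ternary} and~\ref{main}. Evaluating such a mean by Siegel's formula is the familiar step from \cite{DRS,EO,GGSW}; the estimate of Section~\ref{s2} takes the place of homogeneous dynamics. In Section~\ref{s4} we average instead over the lattices containing a fixed vector. This reveals a term of size $X^5/\log X$ and proves Theorem~\ref{optimal}. Section~\ref{s5} proves Theorem~\ref{other}.

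We note what is left open. Theorem~\ref{optimal} does not decide whether the GOE itself has a smaller error. We do not claim that $2/7$ is optimal, nor that Theorem~\ref{other} is optimal for smooth $D$.

\section{Approximate invariance under unipotent subgroups}\label{s2}

\subsection{Preliminaries}

Let $X\gg1$ and $K\ge1$. A function on real ternary forms is \emph{$K$-smooth} if its derivatives of order $j$ are $O_j(K^j)$ for all $j\ge0$. We write $A\lesssim B$ if $A\ll_\eps(XK)^\eps B$ for every $\eps>0$. We use divisor bounds freely. In particular, for $m,J\le(XK)^{O(1)}$ we have $\sum_{0<j\le J}(j,m)\lesssim J$, and there are $\lesssim1$ integers up to $J$ composed of primes dividing $m$.

For a lattice $\Lambda\subset\R^3$ of covolume $1$, put $S(F,\Lambda)=\sum F(Q/X)$, summed over the forms that are integer-valued on $\Lambda$ and vanish at a nonzero point of $\Lambda$. Thus $S(D,\Z^3)=X^6\rho_3^D(X)$. For $\xi\in\mathfrak{sl}_3(\R)$ let $\xi F(Q)=\frac d{dt}F(Q\circ e^{t\xi})|_{t=0}$.

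Let $\ell$ be a primitive vector of the dual lattice $\Lambda^*$. Put $W=\ker\ell$ and $L=\Lambda\cap W$, so that $L$ has covolume $\lambda=|\ell|$. Let $\lambda_1$ be the first minimum of $L$, and put $\mu=\lambda/\lambda_1^2\gg1$.

\begin{proposition}\label{key}
Let $F$ be $K$-smooth and supported in a fixed compact set of forms of signature $(2,1)$. Suppose that $Q(x)\gg|x|^2$ for $Q$ in the support and $x\in W$, that $1\ll\lambda\ll X^{1/2}$, and that $\lambda_1\gg1/\lambda$. If $\xi(x)=\ell(x)w/\lambda$ with $w\in W$ a unit vector, then
\[
S(\xi F,\Lambda)\lesssim K^{5/2}X^5\lambda^2\mu^{1/2}.
\]
\end{proposition}

The proof occupies this section. Let $q=Q|_W$, with bilinear form $\langle x,y\rangle=q(x+y)-q(x)-q(y)$. Fix a basis of $L$. Let $\Delta$ be the discriminant of $q$ and $[x,y]$ the determinant in this basis. Choose $v_0\in\Lambda$ with $\ell(v_0)=1$. Completing the square,
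\begin{equation}\label{coords}
Q(x+zv_0)=q(x+zu)+Nz^2/\Delta\qquad(x\in W),
\end{equation}
where $u\in W$ and $N=N(Q)$. We use $(q,u,N)$ as coordinates.

Let $L^\#$ be the dual of $L$ for $\langle\ ,\ \rangle$. If $q$ is integral, then $L^\#/L$ has order $|\Delta|$, and $q^\#=-\Delta q$ is an integral form on $L^\#$ equivalent to $q$. The form $Q$ is integral exactly when $q$ is integral, $u\in L^\#$, and $N\equiv q^\#(u)\pmod\Delta$. As $-\Delta$ is a norm from $\Q(\sqrt\Delta)$, it is isotropic exactly when $q$ represents $N$ over $\Q$.

When $Q/X$ is in the support of $F$, we have $0<N\asymp X^3$, and $q$ lies in the set $\cQ$ of integral forms with $q(x)\asymp X|x|^2$. Hence
\[
-\Delta\asymp Y:=X^2\lambda^2.
\]
For $k\in L$ define
\[
T_q(k,N)=\sum_{u\in L^\#/L,\ q^\#(u)\equiv N\,(\Delta)}e([k,u]),\qquad e(t)=e^{2\pi it}.
\]
The identity $\Delta[k,u]^2=\langle k,u\rangle^2-4q(k)q(u)$ shows that, in this sum, the integer $y=\Delta[k,u]$ satisfies
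\begin{equation}\label{root}
y^2\equiv4q(k)N\pmod\Delta.
\end{equation}

\subsection{Some counting of binary forms}

Let $f(m)$ be the largest integer whose square divides $m$. The congruence $x^2\equiv z\pmod m$ has $O(m^\eps f((z,m)))$ solutions. Write $h$ for the content of $q$, and put $\Delta=h^2\Delta_0$ and $\omega(q)=h^2f(\Delta_0)$.

\begin{lemma}\label{count}
\begin{enumerate}
\item[\rm(a)] $\sum_{q\in\cQ}\omega(q)\lesssim X^3\lambda^3$.
\item[\rm(b)] Given $\Delta$, $h$ and $0<c\le(XK)^{O(1)}$, there are $\lesssim\mu f(\Delta_0)$ pairs $(q,k)\in\cQ\times L$ with $q(k)=c$.
\item[\rm(c)] $T_q(0,N)\lesssim h\,(N,\Delta)^{1/2}$.
\item[\rm(d)] If $d\mid\Delta$ and $d\ge X/\lambda^2$, then a disc of radius $O(1/\lambda)$ in $W$ contains $O(\omega(q)X\lambda)$ points $u\in L^\#$ with $d\mid q^\#(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In a reduced basis of $L$, the first two coefficients $a,b$ of $q/h$ are $O(X\lambda/h)$, and $b^2\equiv\Delta_0\pmod{4a}$. So given $\Delta$ and $h$ there are $\lesssim\sum_a(a,\Delta_0)X\lambda/(ha)\lesssim X\lambda/h$ forms. Now sum, using $\sum_{|\Delta_0|\ll Y/h^2}f(\Delta_0)\lesssim Y/h^2$.

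(b) Write $k=lk_0$ with $k_0$ primitive, and take $k_0$ as first basis vector. Then $q/h$ has first coefficient $a=c/(hl^2)$, and its second coefficient is a square root of $\Delta_0$ modulo $4a$. So the pairs fall into $\lesssim f(\Delta_0)$ orbits of $\SL(L)$. An element of $\SL(L)$ taking one form in $\cQ$ to another has bounded operator norm. There are $O(\mu)$ such elements, since the vectors of a reduced basis have $O(1)$ and $O(\mu)$ possible images.

(c) Choose coordinates $(x_1,x_2)$ on $L^\#$ in which $q^\#/h$ has first coefficient $a$ prime to $2\Delta$. Then
\[
4aq^\#/h=(2ax_1+bx_2)^2-\Delta_0x_2^2.
\]
If $q^\#\equiv N\pmod\Delta$, then $h\mid N$ and $(2ax_1+bx_2)^2\equiv4aN/h+\Delta_0x_2^2\pmod{h\Delta_0}$. The right side has gcd at most $4(N,\Delta)$ with the modulus. So for each $x_2$, the proportion of admissible $x_1$ is $\lesssim(N,\Delta)^{1/2}/(h|\Delta_0|)$. Multiply by $|\Delta|$.

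(d) The integer $d_0=d/(d,h^2)$ divides both $\Delta_0$ and $q^\#(u)/h$. So $u$ lies in the sublattice $d_0\mid(2ax_1+bx_2)^2$. This has index $\gg d_0/f(d_0)$, and $q^\#\gg hd_0\ge d/h$ at its nonzero points. Differences of points of the disc have $q^\#\ll X^3$. The number of points is therefore
\[
\ll\frac{X^3f(d_0)}{d_0Y^{1/2}}+\Bigl(\frac{X^3h}{d}\Bigr)^{1/2}+1\ll\omega(q)X\lambda.\qedhere
\]
\end{proof}

\subsection{Two mean value estimates}

In this subsection all integer parameters are at most $(XK)^{O(1)}$.

\begin{lemma}\label{ls}
Let $\alpha_m\lesssim1$ be independent of $\Delta$. Summing over $0<|\Delta|\ll Y$ and the characters $\chi$ modulo $\Delta$ with conductor in $[R,2R)$, we have
\[
\sum_\Delta\sum_\chi\Bigl|\sum_{m\le M}\alpha_m\chi(m)\Bigr|^2\lesssim\frac YR(R^2+M)M.
\]
\end{lemma}

\begin{proof}
If the primitive character $\chi^*$ induces $\chi$, the inner sum is bounded by $\sum_{j\mid\Delta}|\sum_m\alpha_{jm}\chi^*(m)|$. Apply Cauchy's inequality in $j$. Each $\chi^*$ arises from $O(Y/R)$ values of $\Delta$. By the large sieve \cite[Theorem 7.13]{IK}, $\sum_{\chi^*}|\sum_m\alpha_{jm}\chi^*(m)|^2\lesssim(R^2+M)M/j$. Sum over $j\le M$.
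\end{proof}

Now fix $\Delta$, $h$ and an integer $N_0\ge1$. Put $d=(N_0,\Delta)$ and $\cU=(\Z/\Delta\Z)^\times$. For each $q\in\cQ$ of discriminant $\Delta$ and content $h$, let $\epsilon_q:\cU/\cU^2\to\{0,1\}$ be any function. Set
\[
\Phi_{q,k}(x)=\epsilon_q(x)T_q(k,N_0x)=\sum_{\chi\bmod\Delta}\widehat\Phi_{q,k}(\chi)\chi(x)\qquad(x\in\cU).
\]
Given coefficients $\gamma(q,k)$ supported on $0<q(k)\le C$, let $\Gamma_\Delta(\chi)=\sum_{q,k}\gamma(q,k)\widehat\Phi_{q,k}(\chi)$.

\begin{lemma}\label{gram}
Let $r\mid\Delta$ and $|\beta_m|\le1$. Summing over the $\chi$ such that the conductor of $\chi^2$ divides $r$, we have
\[
\sum_\chi\Bigl|\Gamma_\Delta(\chi)\sum_{m\le M}\beta_m\chi(m)\Bigr|^2\lesssim d\mu M\Bigl(\min\Bigl(1,\frac{rdC}Y\Bigr)+\frac{dCM}Y\Bigr)\sum_{q,k}\omega(q)|\gamma(q,k)|^2.
\]
\end{lemma}

\begin{proof}
Give $\cU$ the uniform probability measure. Let $\Pi$ be the operator that averages $\Phi(v^2x)$ over $v\in\cU$ with $v\equiv1\pmod r$. It is the orthogonal projection onto the span of these $\chi$. For $\iota=(q,k,m)$ with $(m,\Delta)=1$, put $\Phi_\iota(x)=\Phi_{q,k}(mx)$. The left side is $\|\Pi\sum_\iota\beta_m\gamma(q,k)\Phi_\iota\|^2$. By Schur's test it suffices to bound the absolute row sums of the matrix $(\Pi\Phi_\iota,\Phi_{\iota'})$.

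Replacing $x$ by $v^2x$ replaces $u$ by $vu$ in $T_q$, and so replaces $y$ by $vy$. Substitute $v'^2x$ for $x$ in the inner product and average over $v'\in\cU$. For each $x$ and each pair $u,u'$ we obtain the mean of $e(v'(vy-y')/\Delta)$ over $v,v'$. The mean over $v'$ is a normalized Ramanujan sum, so it is $\lesssim(vy-y',\Delta)/Y$. The admissible $v$ have density $\gtrsim1$ in $1+r\Z$. Hence the mean over $v$ of $(vy-y',\Delta)$ is $\lesssim(y-y',ry,\Delta)$.

Put $j=mq(k)-m'q'(k')$. By \eqref{root},
\[
(y-y',\Delta)\le4d\,(j,\Delta),\qquad(ry,\Delta)\le4rdC.
\]
There are $\lesssim h^2d$ pairs $u,u'$, by Lemma~\ref{count}(c). So an entry of the matrix is $\lesssim h^2d\min(1,rdC/Y)$ if $j=0$, and is $\lesssim h^2d^2(j,\Delta)/Y$ otherwise. In a given row each $j$ occurs $\lesssim\mu f(\Delta_0)$ times, by Lemma~\ref{count}(b), and $|j|\le CM$. Summing over $j$ proves the lemma.
\end{proof}

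\subsection{Conclusion}

We have $\xi F\ll K$. Also, by \eqref{coords}, $\Psi(u,N)=(\xi F)(Q/X)$ is $K$ times a $K$-smooth function of $\lambda(u-u_0)$ and $N/X^3$, with bounded support. Here $u_0$ is the orthogonal projection of $v_0$ to $W$.

First consider the forms with $d=(N,\Delta)>X/\lambda^2$. Given $q$ and $u$ there are $O(X/\lambda^2)$ values of $N$. So by Lemma~\ref{count}(a,d) these forms contribute $\lesssim KX^5\lambda^2$, and we discard them.

For the remaining pairs $(q,N)$, Poisson summation gives
\[
\sum_{u\in L^\#,\ q^\#(u)\equiv N}\Psi(u,N)=\sum_{k\in L}\widehat\Psi(k,N)T_q(k,N),\qquad
\widehat\Psi(k,N)=\frac1\lambda\int_W\Psi(u,N)e(-[k,u])\,du.
\]
The group $e^{t\xi}$ fixes $q$ and $N$ and translates $u$. Hence $\Psi$ is a derivative in $u$, and \emph{the term $k=0$ vanishes}.

By Mellin inversion, write $\widehat\Psi(k,N)=\int\gamma_\tau(q,k)N^{i\tau}d\tau$. With negligible error we may assume $|\tau|\lesssim K$ and $|k|\lesssim K\lambda^2$. Then $0<q(k)\le C$, where $C\lesssim K^2X\lambda^4$. Since $\lambda_1\gg1/\lambda$, the $L$-translates of the support of $\Psi$ have bounded overlap. So Plancherel's theorem gives
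\begin{equation}\label{planch}
\int\sum_k|\gamma_\tau(q,k)|^2d\tau\ll K^2\lambda^{-3}.
\end{equation}

Next we detect isotropy. Write $N=N'N''$, where $N'$ is composed of primes dividing $\Delta$ and $(N'',\Delta)=1$. Given $N'$, the condition that $q$ represent $N$ over $\Q_p$ for all $p\mid\Delta$ is a condition on Hilbert symbols. Its indicator is a function $\epsilon_q(N'')$ on $\cU/\cU^2$. The conditions at the other primes say that $v_p(N'')$ is even whenever the Kronecker symbol $\chi_\Delta(p)$ is $-1$. Let $\alpha(m)\in[0,1]$ be the coefficients of $\zeta(s)^{1/2}$. Comparing Euler factors, the indicator of these conditions is
\[
\sum_{m_1m_2s^2=N''}\alpha(m_1)\,\alpha(m_2)\chi_\Delta(m_2)\,\alpha_\Delta(s),
\]
where $\alpha_\Delta(s)=\alpha(s)$ if $\chi_\Delta(p)=-1$ for all $p\mid s$, and $\alpha_\Delta(s)=0$ otherwise.

Fix $\tau$, $s$ and dyadic ranges $M_i\le m_i<2M_i$. Then $N'\asymp P:=X^3/(s^2M_1M_2)$. For each $\Delta$ there are $\lesssim1$ choices of $(h,N')$. We keep the one contributing most, and put $N_0=N's^2$. Expanding $\Phi_{q,k}(m_1m_2)$ in characters, we must bound
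\[
\Sigma=\sum_\Delta\sum_{\chi\bmod\Delta}|A_1(\chi)A_2(\chi\chi_\Delta)\Gamma_\Delta(\chi)|,\qquad A_i(\chi)=\sum_{M_i\le m<2M_i}\alpha(m)m^{i\tau}\chi(m).
\]
Since $d\ll\min(P,X/\lambda^2)$, we have $dC\le J$ for a number $J$ with
\begin{equation}\label{J}
J\lesssim K^2Y,\qquad JM_1M_2\lesssim K^2Y^2.
\end{equation}
Put $B_\tau^2=P\mu\sum_{q\in\cQ}\sum_k\omega(q)|\gamma_\tau(q,k)|^2$. We claim that
\begin{equation}\label{claim}
\Sigma\lesssim KY(M_1M_2)^{1/2}B_\tau.
\end{equation}
We may restrict the conductors of $\chi$ and $\chi\chi_\Delta$ to dyadic ranges $[R_1,2R_1)$ and $[R_2,2R_2)$. The conductor of $\chi^2$ divides both. There are three cases.

\medskip\noindent
(i) $R_1\le M_1$. Apply Cauchy's inequality, with Lemma~\ref{ls} for $A_1$ and Lemma~\ref{gram} for $A_2\Gamma_\Delta$. This gives
\[
\Sigma^2\lesssim Y^2M_1M_2B_\tau^2\Bigl(\frac{R_1}Y+\frac{M_1}{R_1Y}\Bigr)\Bigl(\min\Bigl(1,\frac{R_1J}Y\Bigr)+\frac{JM_2}Y\Bigr).
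\]
The product of the two brackets is at most $R_1/Y+(R_1JM_2+JM_1+JM_1M_2)/Y^2$. This is $\lesssim K^2$ by \eqref{J}.

\medskip\noindent
(ii) $R_2\le M_2$. Argue in the same way with $A_1$ and $A_2$ interchanged.

\medskip\noindent
(iii) $R_1>M_1$ and $R_2>M_2$. Lemma~\ref{ls} applied to $A_i^2$ gives $\sum_{\Delta,\chi}|A_i|^4\lesssim Y^2M_i^2$. Lemma~\ref{gram} with $M=1$ and $r=|\Delta|$ gives $\sum_{\Delta,\chi}|\Gamma_\Delta|^2\lesssim K^2B_\tau^2$. Apply H\"older's inequality.

\medskip
This proves \eqref{claim}. By \eqref{planch} and Lemma~\ref{count}(a), the integral of $B_\tau$ over $|\tau|\lesssim K$ is $\lesssim(P\mu)^{1/2}K^{3/2}X^{3/2}$. Hence $\int\Sigma\,d\tau\lesssim K^{5/2}X^5\lambda^2\mu^{1/2}/s$. Summing over $s$, $M_1$ and $M_2$ proves Proposition~\ref{key}.\qed

\section{The number of isotropic ternary forms: Proof of Theorems~\ref{ternary} and~\ref{main}}\label{s3}

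\subsection{Local densities and Siegel's formula}

The following computation is not new in substance. The two Euler products occur in \cite{IS}, and the Dirichlet series of the isotropic classes is studied in \cite{GGSW}. We derive it by the recursion of \cite{BCFJK}, which treats $p=2$ along with the other primes.

\begin{lemma}\label{local}
For $\Re s\ge1$, let $Z_p(s)$ be the integral of $|N(Q)|_p^{s-1}$ over the isotropic ternary forms over $\Z_p$. Then $Z(s)=2\prod_p(1-p^{-1})^{-1}Z_p(s)$ for $\Re s>1$.
\end{lemma}

\begin{proof}
Put $y=p^{-s}$ and $x=py$. We need the mean of the function equal to $x^{v_p(N)}$ on isotropic forms and $0$ elsewhere. If the reduction is a pair of distinct lines, then $N$ is uniform on $p\Z_p$. The form is isotropic if the lines are rational or $v_p(N)$ is even. So the conditional means for rational and for conjugate lines are
\[
e_+=(p-1)y/(1-y),\qquad e_-=(p-1)y^2/(1-y^2).
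\]
Let $A$ be the mean given that the reduction is a double line, and $Z^*$ the mean given that $c_{11}$ is a unit. Sorting by the reduction,
\begin{align*}
Z_p&=(1-p^{-1})(1-p^{-3})+\tfrac{p^3-1}{p^6}\bigl(\tfrac{p^2+p}2e_++\tfrac{p^2-p}2e_-+A\bigr)+p^{-6}x^3Z_p,\\
Z^*&=1-p^{-1}+\tfrac{p^2-1}{2p^3}(e_++e_-)+p^{-3}A.
\end{align*}
For the double line $x_1^2=0$, pass to $p^{-1}Q(px_1,x_2,x_3)$, which divides $N$ by $p$. The new reduction is a uniform binary form in $x_2,x_3$. If it is nondegenerate, then $v_p(N)=1$, and the form is isotropic exactly when it splits. Let $A'$ be the mean when it is a nonzero multiple of a square. In that case we repeat the step, and the next binary form has a prescribed unit diagonal coefficient. Thus
\[
A=x\bigl(\tfrac{p^2-1}{2p^2}x+\tfrac{p^2-1}{p^3}A'+p^{-3}x^3Z^*\bigr),\qquad A'=x\bigl(\tfrac{p-1}{2p}x+\tfrac1pA'\bigr).
\]
Solving these four equations shows that $Z_p(s)$ is $(1-p^{-1})(1-p^{-3})$ times the factor at $p$ in \eqref{Z}.
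\end{proof}

Let $G$ be either $\SL_3$ or the stabilizer of $e_1=(1,0,0)$ in $\SL_3$. In the first case fix the invariant $N\ne0$. In the second case fix also $a=c_{11}$, with $aN<0$. By Witt's theorem, the isotropic forms with these invariants form a single $G$-orbit, over $\Q$ and over every completion. The stabilizer is an ${\rm SO}_3$ or an anisotropic ${\rm SO}_2$, and has Tamagawa number $2$. The group $G$ has Tamagawa number $1$ and satisfies strong approximation.

Unfolding gives Siegel's formula, in the form due to Weil \cite{We}: \emph{the mean over $G(\R)/G(\Z)$ of the part of $S(F,\Lambda)$ with the given invariants is $2\sigma_\infty\prod_p\sigma_p$.} Here $\sigma_p$ is the density, at the given invariants, of the image of Haar measure on the isotropic forms over $\Z_p$. Likewise $\sigma_\infty$ is the density for $F(Q/X)dQ$ on the indefinite forms. The primes are taken in increasing order.

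In the first case, scaling shows that $\sigma_p(N)$ depends only on $v_p(N)$. So Lemma~\ref{local} gives $2\prod_p\sigma_p(N)=\fS(|N|)$. Therefore
\begin{equation}\label{mean}
E(F,\Lambda):=S(F,\Lambda)-X^6I_F(X)\quad\text{has mean }0\text{ over }\SL_3(\R)/\SL_3(\Z),
\end{equation}
whenever $F$ is compactly supported on nondegenerate forms.

\subsection{Weights of compact support}

By reduction theory, each unimodular lattice is $\Lambda=g\,{\rm diag}(t_1,t_2,t_3)\Z^3$. Here $g$ lies in a fixed compact subset of $\SL_3(\R)$, $t_1\le t_2\le t_3$, and $t_1t_2t_3=1$. The $t_i$ are comparable to the successive minima. Their distribution is dominated, up to a constant, by $(t_1/t_3)^2d^\times t_1\,d^\times t_3$. The function
\[
H(\Lambda)=t_1^{-3/2}t_3
\]
is therefore integrable.

\begin{proposition}\label{compact}
Let $F$ be $K$-smooth and supported in a fixed compact set of nondegenerate forms. If $t_1\gg X^{-2}$, then $E(F,\Lambda)\lesssim K^{5/2}X^5H(\Lambda)$.
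\end{proposition}

\begin{proof}
We start with a trivial bound. In the reduced basis, the forms counted have $c_{ij}\ll Xt_it_j$. As $N\ne0$, there are none unless $Xt_1t_3\gg1$ and $Xt_2^2\gg1$. So their number is
\begin{equation}\label{triv}
\ll X^6\bigl(1+(Xt_1^2)^{-1}\bigr)\bigl(1+t_3/X\bigr).
\end{equation}

We next show that for bounded $\xi\in\mathfrak{sl}_3(\R)$ and $t_1\gg X^{-2}$,
\begin{equation}\label{deriv}
S(\xi F,\Lambda)\lesssim K^{5/2}X^5H(\Lambda).
\end{equation}
For $t_1\le X^{-1/2}$ this follows from \eqref{triv}, so let $t_1>X^{-1/2}$. By a partition of unity and the symmetry $Q\mapsto-Q$, we may suppose $F$ is supported near one form $Q_0$ of signature $(2,1)$.

The functionals $\ell$ such that $Q_0$ is positive definite on $\ker\ell$ form an open cone. As $\ell$ ranges over any open set, the maps $x\mapsto\ell(x)w$ with $w\in\ker\ell$ span $\mathfrak{sl}_3$. Indeed, a matrix orthogonal to all of them under the trace form has an open set of left eigenvectors, and so is scalar. Hence there are finitely many narrow cones with the following property. For any choice of one $\ell$ from each, $\xi$ is a bounded linear combination of elements as in Proposition~\ref{key}.

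Each cone contains a suitable primitive $\ell\in\Lambda^*$. In the coordinates given by $g$, the vectors of $\Lambda^*$ are $(j_1/t_1,j_2/t_2,j_3/t_3)$ with $j_i\in\Z$. Take $|j_1|$ to be a large fixed prime. The points with $j_1\nmid j_2$ are spaced $O(1/t_1)$ apart in the last two coordinates, so one of them lies in the cone. It is primitive and has $\lambda\asymp1/t_1$. Since $j_1\ne0$, we have $\lambda_1\gg t_2$. Thus $\lambda^2\mu^{1/2}\ll t_1^{-2}(t_3/t_2)^{1/2}=H(\Lambda)$, and Proposition~\ref{key} gives \eqref{deriv}.

The derivative of $S(F,e^{t\xi}\Lambda)$ at $t=0$ is $-S(\xi F,\Lambda)$. Join $\Z^3$ to $\Lambda$ by the path ${\rm diag}(t_1,t_2,t_3)^v\Z^3$, $0\le v\le1$, followed by a path of bounded length. The total length is $\lesssim1$, and $H\ll H(\Lambda)$ along the way. So for $t_1\gg X^{-2}$,
\begin{equation}\label{diff}
S(F,\Lambda)-S(F,\Z^3)\lesssim K^{5/2}X^5H(\Lambda).
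\end{equation}
The integral of \eqref{triv} over $t_1<X^{-2}$ is $\ll X^5\int t_3^{-1}d^\times t_1\,d^\times t_3\ll X^5$. Integrating \eqref{diff} and using \eqref{mean}, we find $E(F,\Z^3)\lesssim K^{5/2}X^5$. With \eqref{diff} this proves the proposition.
\end{proof}

The same integration shows that $I_F(X)\ll1$ for such $F$.

\subsection{General weights}

Suppose the derivatives of $D$ of order $j$ are $O_{j,A}(K^j(1+|Q|)^{-A})$ for all $j,A$. We show that
\begin{equation}\label{general}
E(D,\Z^3)\lesssim K^{5/2}X^5.
\end{equation}
Write
\[
Q=\kappa_1(x_1+u_{12}x_2+u_{13}x_3)^2+Q',\qquad Q'=\kappa_2(x_2+u_{23}x_3)^2+\kappa_3x_3^2.
\]
Use a finite smooth partition of unity, homogeneous of degree $0$ in $Q$, followed by another in $Q'$. After rotating the coordinates, we may assume on the support of each resulting cutoff $\chi$ that $|\kappa_1|\asymp|Q|$ and $|\kappa_2|\asymp|Q'|$. Then $|\kappa_3|\ll|\kappa_2|\ll|\kappa_1|$ and $u_{ij}\ll1$.

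Let $B$ be the group of matrices $b={\rm diag}(b_1,b_2,b_3)^{1/2}\nu$, with $b_i>0$ and $\nu$ upper unitriangular. Its right Haar measure is $db=(b_1/b_3)\,d\nu\prod d^\times b_i$. It acts simply transitively on the forms whose $\kappa_i$ have given signs. Choose a smooth $\psi\ge0$, compactly supported on these eight orbits, with $\int_B\psi(Q\circ b^{-1})db=1$ on them. Then on $N\ne0$,
\[
(\chi D)(Q)=\int_BF_b(Q\circ b^{-1})\,db,\qquad F_b(Q)=\psi(Q)(\chi D)(Q\circ b).
\]
Only $b$ with $b_3\ll b_2\ll b_1$ and $\nu$ bounded occur. For these, $(1+b_1)^AF_b$ is uniformly $K$-smooth. To see this for $\chi$, note that $(Q\circ b)'=Q'\circ b'$, where the lower right block $b'$ of $b$ has norm $O(b_2^{1/2})$.

Put $\delta=(b_1b_2b_3)^{1/6}$. The error $E$ for the piece $F_b(Q\circ b^{-1})$ equals $E(F_b,\Lambda_b)$ at scale $X\delta^2$, where $\Lambda_b$ is the image of the rotated $\Z^3$ under $\delta^{-1}b$. This lattice has $t_1\gg b_3^{1/2}/\delta$ and $t_3\ll b_1^{1/2}/\delta$. If $b_3\ge1/X$, then $X\delta^2t_1^2\gg1$, and Proposition~\ref{compact} applies. These pieces contribute
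\[
\lesssim K^{5/2}X^5\int\frac{\delta^{21/2}b_1^{1/2}b_3^{-3/4}}{(1+b_1)^A}\,db
\ll K^{5/2}X^5\int_{1/X\le b_3\ll b_2\ll b_1}\frac{b_1^{13/4}b_2^{7/4}}{(1+b_1)^A}\prod d^\times b_i\lesssim K^{5/2}X^5.
\]

The pieces with $b_3<1/X$ have main terms $\ll X^6\delta^{12}(1+b_1)^{-A}$, whose integral is $O(X^5)$. The integral forms that these pieces count satisfy $|N|\ll|Q|^2$, as do the forms with $N=0$. There are $O(U^{5+\eps})$ such forms with $|Q|\le U$. Indeed, $N$ is linear in $c_{33}$ with coefficient $\Delta=c_{12}^2-4c_{11}c_{22}$. Each value of $\Delta$ arises from $O(U^{1+\eps})$ triples, and leaves $O(U^2/\max(1,|\Delta|))$ values of $c_{33}$. This proves \eqref{general}.

\subsection{Conclusion}

Taking $K=1$ in \eqref{general} proves Theorem~\ref{ternary} for Schwartz functions. For a uniform distribution, choose $K$-smooth functions $D_-\le D\le D_+$ that differ only within $O(1/K)$ of the boundary. For $K\le X$ we have $\rho_3^{D_+}(X)-\rho_3^{D_-}(X)\ll1/K$. Both $\rho_3^D$ and $I_D$ are monotone in $D$, so
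\[
\rho_3^D(X)-I_D(X)\lesssim K^{-1}+K^{5/2}X^{-1}.
\]
Taking $K=X^{2/7}$ completes the proof of Theorem~\ref{ternary}.

We turn to the case $n=3$ of Theorem~\ref{main}; the other cases are Theorem~\ref{other}. Since $N$ is linear in $c_{33}$ with coefficient $\Delta$, and $\Delta$ is linear in $c_{22}$ with coefficient $-4c_{11}$, the function $|N|^{s-1}$ is locally integrable for $\Re s>0$. Let $D$ be as in \eqref{general}. Integration by parts in the radial direction gives $M_D(s)\ll_jK^j(1+|s|)^{-j}$ for $3/5\le\Re s\le2$. By Mellin inversion,
\begin{equation}\label{mellin}
I_D(X)=\frac1{2\pi i}\int_{\Re s=2}\zeta(s)^{1/2}Z_0(s)M_D(s)X^{3s-3}ds.
\end{equation}
Move the contour into the classical zero-free region, with a loop around $s=1$, as in the Selberg--Delange method \cite[Chapter II.5]{Te}. This gives
\[
I_D(X)=R_D(X)+O(K^2e^{-c\sqrt{\log X}}).
\]
With a zero-free half-plane and $K=1$, move instead to $\Re s=\theta+\eps$. This settles smooth $D$. For uniform $D$, Cauchy's inequality gives $M_{D_+-D_-}(s)\ll K^{-1/2}$ on $[3/5,1]$, so $R_{D_+}-R_{D_-}\ll K^{-1/2}$. Take $K=e^{c\sqrt{\log X}/3}$.\qed

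\section{A term of size $X^5/\log X$: Proof of Theorem~\ref{optimal}}\label{s4}

Fix a smooth $F\ge0$, not identically zero, compactly supported on the forms of signature $(1,2)$ with $c_{11}>0$. Let $\cP$ be the space of unimodular lattices containing $e_1$ as a primitive vector, with its invariant probability measure. Put $\cL=\log X$.

\begin{proposition}\label{secondary}
As $X\to\infty$,
\[
\int_{\cP}E(F,\Lambda)\,d\Lambda\sim-\frac{X^5}{\sqrt2\,\pi\cL}\int F(Q)\frac{dQ}{c_{11}}.
\]
\end{proposition}

\subsection{Expansion in real characters}

By the second case of Siegel's formula,
\[
\int_{\cP}S(F,\Lambda)\,d\Lambda=2X^2\sum_{a,m\ge1}\Theta(a/X,m/X^3)\prod_p\sigma_p(a,-m).
\]
Here $\Theta$ is smooth and compactly supported in $(0,\infty)^2$. Its Mellin transform is $\widetilde\Theta(u,w)=\int F(Q)c_{11}^{u-1}|N|^{w-1}dQ$.

By scaling, $\sigma_p(a,N)$ depends only on the valuations of $a$ and $N$ and the square class of $aN$. Since the total mass is at most $1$, this also gives $\sigma_p(a,N)\ll p^{v_p(aN)}$. For $p\nmid2aN$, completing the square gives $\sigma_p(a,N)=1+(\frac{aN}p)p^{-1}$.

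Let $\eta$ be a real primitive Dirichlet character of conductor $r$, and let $\eta_p$ be the components of the associated idele class character. Let $\sigma_p^\eta(a,N)$ be the mean of $\sigma_p(a,vN)\eta_p(v)$ over $v\in\Z_p^\times$, and put $\sigma^\eta=\prod_p\sigma_p^\eta$. For $a\asymp X$ and $-N\asymp X^3$, the series $\sum_\eta\sigma^\eta(a,N)r^{-z}$ is an Euler product. Its factors at $p\nmid2aN$ are $1+(\frac{aN}p)p^{-1-z}$. As $aN<0$, it continues holomorphically to $\Re z\ge-1/4$, where it is $\ll(X(1+|z|))^{O(1)}$. Its value at $z=0$ is $\prod_p\sigma_p(a,N)$.

Let $\varphi$ be a smooth cutoff equal to $1$ near $0$. For a large constant $B$, a contour shift in $z$ now gives
\begin{equation}\label{expand}
\int_{\cP}S(F,\Lambda)\,d\Lambda=2X^2\sum_\eta\varphi(r/X^B)J_\eta+O(1),\qquad J_\eta=\sum_{a,m\ge1}\Theta(a/X,m/X^3)\sigma^\eta(a,-m).
\end{equation}
The quantity $\sigma_p^\eta(a,N)\eta_p(aN)$ depends only on valuations, and $\prod_p\eta_p(aN)=\eta(-1)$. Hence
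\[
J_\eta=\frac{\eta(-1)}{(2\pi i)^2}\iint\widetilde\Theta(u,w)X^{u+3w}\prod_p\cD_p(u,w)\,du\,dw,
\]
with $\Re u,\Re w>1$, where
\[
\cD_p(u,w)=(1-p^{-1})^{-2}\int_{Q/\Z_p\text{ isotropic}}\eta_p(c_{11}N)\,|c_{11}|_p^{u-1}|N|_p^{w-1}dQ.
\]

\begin{lemma}\label{euler}
We have $\prod_p\cD_p=L(u,\eta)L(w,\eta)^{1/2}\zeta(u+w)^{1/2}G_\eta(u,w)$. The function $G_\eta$ is holomorphic and $O(r^{-1+\eps})$ for $\Re u\ge-1/100$ and $\Re w\ge4/5$. For the trivial character, $G_1(0,1)=1$.
\end{lemma}

\begin{proof}
Let $g(a)$ be $(1-p^{-1})^{-1}$ times the integral of $\eta_p(N)|N|_p^{w-1}$ over the isotropic forms with $c_{11}=a$. Let $g_j$ be the mean of $\eta_p(a)g(a)$ over $v_p(a)=j$. Then $\cD_p=\sum_{j\ge0}g_jp^{-ju}$.

For fixed $a$, integrating first in $c_{33}$ and then in $c_{12}$ shows that $\int|N|_p^{-4/9}\ll1$, uniformly in $a$ and $p$. By H\"older's inequality, a set of measure $m$ contributes $O(m^{11/20})$ to $g(a)$.

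Let $v_p(a)=j\ge1$, and suppose $|a|_p<\max(|c_{12}|_p,|c_{13}|_p)^2$. After a change of the variables $x_2,x_3$ we have $c_{13}=0$. Then $N=c_{33}\Delta+ac_{23}^2$, and $\Delta=c_{12}^2-4ac_{22}$ is a square with $|\Delta|_p=|c_{12}|_p^2$. So $Q$ is isotropic and $N$ is uniform on $c_{12}^2\Z_p$, just as for $a=0$. The excluded set has measure $p^{-2\lceil j/2\rceil}$. Hence
\[
g(a)=g(0)+O(p^{-1.1\lceil j/2\rceil}),\qquad g(0)=1+\eta(p)p^{-w}+O(p^{-1.1})\quad\text{if }p\nmid r.
\]

Now let $a$ be a unit and $p$ odd. Then $Q\cong\langle a\rangle\perp q'$ with $q'$ uniform, and $N=a\,{\rm disc}(q')$. Modulo $p$, the form $q'$ is split, nonsplit or of rank one with probabilities $(p^2-1)/2p^2$, $(p-1)^2/2p^2$ and $(p^2-1)/p^3$. In the last case $N$ is uniform on $p\Z_p$, and $Q$ reduces to a pair of lines that are rational with probability $1/2$. Hence
\[
g_0=1+\tfrac12\eta(p)p^{-w}+O(p^{-1.1})\quad(p\nmid r),\qquad g_0\ll p^{-1}\quad(p\mid r).
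\]

If $p\mid r$, then $\eta_p$ has mean zero on units, and so $\cD_p\ll p^{-1}$. If $p\nmid r$, then
\begin{align*}
(1-\eta(p)p^{-u})\cD_p&=g_0+\eta(p)p^{-u}(g(0)-g_0)+O(p^{-1.07})\\
&=1+\tfrac12\eta(p)p^{-w}+\tfrac12p^{-u-w}+O(p^{-1.07}).
\end{align*}
The factor at $2$ is bounded in the same way, and the factorization follows. For $\eta=1$ and $(u,w)=(0,1)$, the left side equals $g(0)$. This is $(1-p^{-1})^{-1}$, because every form with $c_{11}=0$ is isotropic. So each Euler factor of $G_1(0,1)$ is $1$.
\end{proof}

\subsection{The nontrivial characters}

We use two theorems of Heath-Brown \cite[Theorems 2 and 3]{HB}. Let $\eta$ run over the real primitive characters with $1<r\le R$, and fix $1/2\le\sigma\le1$. Then
\[
\sum_\eta|L(\sigma+it,\eta)|^4\ll(R(1+|t|))^{1+\eps},\qquad
\sum_\eta n(\sigma,T,\eta)\ll(RT)^\eps R^{\frac{3-3\sigma}{2-\sigma}}T^{\frac{3-2\sigma}{2-\sigma}},
\]
where $n(\sigma,T,\eta)$ counts the zeros of $L(s,\eta)$ with $\Re s\ge\sigma$ and $|\Im s|\le T$.

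Use the variables $w$ and $z=u+w$, so that $X^{u+3w}=X^{z+2w}$. For $\eta\ne1$, move to $\Re w=\Re z=1+1/\cL$. There $\Re u=0$, and Lemma~\ref{euler} with the convexity bound gives
\begin{equation}\label{Jtriv}
J_\eta\ll X^3\cL\,r^{-1/2+\eps}.
\end{equation}
The part with $|\Im w|>T$ is smaller than this bound by a factor $T^{-A}$, for any $A$. Likewise the horizontal segments at height $\pm T$ in the shifts below contribute $O(X^3\cL\,r^{O(1)}T^{-A})$.

If $r\le2\cL^{200}$, take $T=\cL$. By Siegel's theorem and the classical zero-free region, we may move $w$ to $\Re w=1-\cL^{-1/2}$ with $z$ fixed. These characters contribute $O(X^3\cL^{-3})$ in total.

If $R\le r<2R$ with $R>\cL^{200}$, take $T=R^{1/100}$. Only $O(R^{0.47})$ characters have a zero with $\Re w\ge0.82$ and $|\Im w|\le T$. By \eqref{Jtriv} they contribute $O(X^3\cL R^{-1/50})$. For the others, move $w$ to $\Re w=0.83$ and then $z$ to $\Re z=1.33$, so that $\Re u=1/2$. By H\"older's inequality and the fourth moment bound, they contribute $O(X^{2.99}R^\eps+X^3\cL R^{-1})$. Summing over dyadic $R\ll X^B$, we obtain
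\begin{equation}\label{nontriv}
\sum_{\eta\ne1}|\varphi(r/X^B)J_\eta|\ll X^3\cL^{-3}.
\end{equation}

\subsection{Conclusion}

In $J_1$, move $u$ to $\Re u=0$ with $\Re w=1+1/\cL$. By Lemma~\ref{local}, the residue of $\prod_p\cD_p$ at $u=1$ is $Z(w)/2$. Also $\widetilde\Theta(1,w)=M_F(w)$. So by \eqref{mellin} the residue contributes exactly $X^6I_F(X)$ to \eqref{expand}. The rest of $J_1$ is
\[
\frac1{(2\pi i)^2}\iint\Xi(w,z)\,\zeta(w)^{1/2}X^{2w}\,\zeta(z)^{1/2}X^z\,dw\,dz,\qquad\Xi=\widetilde\Theta(u,w)\zeta(u)G_1(u,w).
\]
The function $\Xi$ is holomorphic and rapidly decreasing when $\Re w$ and $\Re z$ are within $1/200$ of $1$. Deform both contours into the zero-free region, with loops around $1$. The integral is then asymptotic to
\[
\Xi(1,1)\,X^3(2\pi\cL)^{-1/2}(\pi\cL)^{-1/2},\qquad\Xi(1,1)=-\tfrac12\widetilde\Theta(0,1).
\]
Together with \eqref{expand} and \eqref{nontriv}, this proves Proposition~\ref{secondary}.

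To deduce Theorem~\ref{optimal} we need two facts about $\cP$. Let $\tau$ be the first minimum of the projection of $\Lambda$ along $e_1$. This projection is a random unimodular planar lattice, so $\tau<T$ with probability $O(T^2)$.

First, \emph{$H^{11/10}$ is integrable on $\cP$}. We have $t_3\ll1/\tau$. Fix the projection and a small $y$. It has $O(y\tau^{-1/2})$ nonzero vectors shorter than $y\tau^{1/2}$. Each lifts to a vector this short with probability $O(y\tau^{1/2})$. So $t_1<y\tau^{1/2}$ with probability $O(y^2)$. The conditional mean of $H^{11/10}$ is therefore $O(\tau^{-77/40})$, which is integrable.

Second, \emph{$E(F,\Lambda)\ll X^{5+\eps}H(\Lambda)$ on all of $\cP$}. By Proposition~\ref{compact} we may assume that $t_1<X^{-2}$ and $X$ is large, so that $\tau\ll X^{-2}$. Then $\Lambda$ has a rank two sublattice of covolume $\tau$ containing $e_1$. If $Q/X$ is in the support of $F$, its discriminant on this sublattice is nonzero and $O(X^2\tau^2)$, so $Q$ is not integral. Thus $S(F,\Lambda)=0$ and $E(F,\Lambda)\ll X^6\ll X^5H$.

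Now let $\mathcal S_j$ be the set of Schwartz functions with $|E(D,\Z^3)|\le jX^{5-1/j}$ for all $X\ge2$. It is closed, convex and symmetric. Suppose it has an interior point. Then $|E(D,\Z^3)|\le\|D\|X^{5-1/j}$ for some continuous seminorm $\|\cdot\|$. Applying this to translates of $F$ gives $E(F,\Lambda)\ll H^AX^{5-1/j}$ for some $A$. Interpolating with the second fact gives $E(F,\Lambda)\ll X^{5-\delta}H^{11/10}$ on $\cP$ for some $\delta>0$. By the first fact, this contradicts Proposition~\ref{secondary}.

So $\bigcup_j\mathcal S_j$ is meagre, and by Baire's theorem it is a proper linear subspace. Every real Schwartz function is a difference of two positive ones, so some smooth distribution lies outside it.\qed

\section{Forms in $n\ne3$ variables: Proof of Theorem~\ref{other}}\label{s5}

Put $m=n(n+1)/2$. It suffices to count the isotropic forms in any convex set $\mathcal C\subset[-X,X]^m$ with a uniform error $O(X^{m-1+\eps})$. Indeed, after a dyadic partition of unity, a Schwartz function is a superposition of indicators of boxes with rapidly decreasing weights.

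The case $n=1$ is trivial. For $n=2$ the discriminant must be a square, and the divisor bound gives $O(X^{2+\eps})$ forms. For $n\ge4$ there are $O(X^{m-1})$ singular forms, and the positive and negative definite cones are convex. By Hasse--Minkowski it is therefore enough to count, in any convex set, the forms that are isotropic over every $\Q_p$. For $n\ge5$ this is no condition, and the error is $O(X^{m-1})$.

Let $n=4$. For squarefree $s$, let $\theta_s$ be the indicator of anisotropy at all $p\mid s$. Our count is $\sum_s\mu(s)\sum_{Q\in\mathcal C}\theta_s(Q)$, where $\mu$ is now the M\"obius function. If $\theta_p(Q)=1$, then $Q$ has nonzero discriminant, and modulo $p$ it lies in the variety $\mathcal Y$ of products of two linear forms \cite[\S3]{BCFJK}. This variety has codimension $3$. In particular each $Q$ has $O(X^\eps)$ such $s$.

If $s>X$, then $s$ has a prime factor exceeding $X^{1/2}$ or a divisor in $(X^{1/2},X]$. By \cite[Theorem 3.3]{Bh}, the number of forms lying in $\mathcal Y$ modulo some prime $p>M$ is $O(X^{10}/M^2+X^8)$. For $s'\le X$, the number lying in $\mathcal Y$ modulo $s'$ is $O(X^{10}s'^{-3+\eps})$. So the terms $s>X$ contribute $O(X^{9+\eps})$, and so do their expected values.

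For $s\le X$ we show that
\begin{equation}\label{four}
\sum_{Q\in\mathcal C}\theta_s(Q)={\rm vol}(\mathcal C)\prod_{p\mid s}(1-\rho_4(p))+O(X^{9+\eps}/s).
\end{equation}
Split the integral forms into cosets of the lattice with basis $l_1^2,\dots,l_{10}^2$, where the $l_i$ are the linear forms $x_j$ and $x_j+x_k$. In a coset write $Q=Q_0+\sum z_il_i^2$. One index at a time, replace the sum over $z_i\in\Z$ by the integral over $\R\times\prod_{p\mid s}\Z_p$. At each step we fix the other nine coordinates and compare a sum with an integral along a line. Only the lines that meet $\mathcal Y$ modulo every $p\mid s$ matter. They fill $O(s^{7+\eps})$ classes modulo $s$, so they have total measure $O(X^9s^{-2+\eps})$.

On one line, $\mathcal C$ cuts out an interval. Over $\Q_p$, either the restriction $Q_3$ of $Q$ to $\ker l_i$ is isotropic, or $Q\cong Q_3\perp\langle z-z_p\rangle$ for some $z_p\in\Q_p$. So $\theta_p$ either vanishes or is the indicator that $z-z_p$ lies in one square class. This set is a disjoint union of residue classes, with at most $p$ to each modulus $p^j$. If $z_p\in\Z_p$, those of modulus $p^j$ are congruent to $z_p$ modulo $p^{j-1}$ (modulo $2^{j-3}$ if $p=2$).

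Combine the primes dividing $s$. There are $O(sX^\eps)$ classes of modulus at most $8sX$, and each gives an error $O(1)$. The other classes lie in $O(X^\eps)$ classes of modulus exceeding $X$, and so contribute $O(X^\eps)$. Thus the error on each line is $O(sX^\eps)$. This proves \eqref{four}, and summing over $s$ gives the case $n=4$.

Finally, for the cube $[-\frac12,\frac12]^m$, the function $X^m\rho_n^D(X)$ is constant on each interval $[2j,2j+2)$. When $n\ge4$, the main term $X^m\rho_n^D$ increases by $\gg X^{m-1}$ on that interval. So the error is not $o(X^{-1})$.\qed

\begin{thebibliography}{99}
\bibitem{Al} L. Alp\"oge, note announcing a proof of the Riemann hypothesis, 20 November 2026, \texttt{alpo.ge/remark.pdf}.
\bibitem{Bh} M. Bhargava, The geometric sieve and the density of squarefree values of invariant polynomials, arXiv:1402.0031.
\bibitem{BCFJK} M. Bhargava, J. E. Cremona, T. A. Fisher, N. G. Jones and J. P. Keating, What is the probability that a random integral quadratic form in $n$ variables has an integral zero?, arXiv:1502.05992.
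\bibitem{DRS} W. Duke, Z. Rudnick and P. Sarnak, Density of integer points on affine homogeneous varieties, \emph{Duke Math. J.} 71 (1993).
\bibitem{EO} A. Eskin and H. Oh, Representations of integers by an invariant polynomial and unipotent flows, \emph{Duke Math. J.} 135 (2006).
\bibitem{GGSW} A. Gamburd, A. Ghosh, P. Sarnak and J. P. Whang, On indefinite integral ternary quadratic forms, arXiv:2603.05849.
\bibitem{HB} D. R. Heath-Brown, A mean value estimate for real character sums, \emph{Acta Arith.} 72 (1995).
\bibitem{Ho} C. Hooley, On ternary quadratic forms that represent zero II, \emph{J. reine angew. Math.} 602 (2007).
\bibitem{IS} T. Ibukiyama and H. Saito, On zeta functions associated to symmetric matrices I, \emph{Amer. J. Math.} 117 (1995).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Ja} H. Jacquet, Repr\'esentations distingu\'ees pour le groupe orthogonal, \emph{C. R. Acad. Sci. Paris} 312 (1991).
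\bibitem{LRS} D. Loughran, N. Rome and E. Sofos, The leading constant for rational points in families, arXiv:2210.13559.
\bibitem{OAI} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, 30 September 2026, \texttt{github.com/openai/math}.
\bibitem{PV} B. Poonen and J. F. Voloch, Random Diophantine equations, in \emph{Arithmetic of Higher-Dimensional Algebraic Varieties}, Birkh\"auser, 2004.
\bibitem{Se} J.-P. Serre, Sp\'ecialisation des \'el\'ements de ${\rm Br}_2(\Q(T_1,\dots,T_n))$, \emph{C. R. Acad. Sci. Paris} 311 (1990).
\bibitem{So} E. Sofos, Serre's problem on statistics of Brauer symbols, arXiv:2609.13142.
\bibitem{Te} G. Tenenbaum, \emph{Introduction to Analytic and Probabilistic Number Theory}, 3rd ed., Amer. Math. Soc., 2015.
\bibitem{We} A. Weil, \emph{Adeles and Algebraic Groups}, Birkh\"auser, 1982.
\end{thebibliography}

\end{document}
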